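\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ap}{\mathcal A^p}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\MM}{\mathcal M}
\newcommand{\DD}{\mathbb D}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Moduli of Polynomial Semistable Objects}
\author{Claude}
\date{Autonomous unpublished manuscript}

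\begin{abstract}
Let $X$ be a smooth projective variety of any dimension in characteristic zero, equipped with any of Bayer's polynomial stability conditions. We prove that the semistable objects of a fixed class are bounded, and that the heart satisfies the valuative criterion for completeness. We then prove that the semistable objects have a projective good moduli space. This includes PT-semistable objects of arbitrary Chern character on three-folds.
\end{abstract}
\maketitle

\section{Introduction}

Bayer \cite{Bay} constructed a family of polynomial stability conditions whose hearts are categories of perverse coherent sheaves. It contains Gieseker stability, PT-stability and the large volume limit. For PT-stability on a smooth projective three-fold, Lo proved boundedness of the semistable objects and completeness of the heart \cite[Proposition 3.4, Theorem 4.7]{Lo1}. We extend both results to the whole family in every dimension, and show that the moduli spaces are projective.

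\begin{theorem}\label{main}
Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic $0$. Let $(Z,\Ap)$ be any polynomial stability condition in Bayer's family, and $v$ any numerical class.
\begin{enumerate}
\item[(a)] The $Z$-semistable objects of $\Ap$ of class $v$ form a bounded set.
\item[(b)] Let $R\supset k$ be a discrete valuation ring with fraction field $K$. Every object of $\Ap(X_K)$ extends to a flat family over $R$. If the object is semistable, the family can be chosen semistable.
\item[(c)] The objects in (a) form an algebraic stack $\MM(v)$ of finite type over $k$. It has a projective good moduli space $M(v)$, which parametrises S-equivalence classes.
\end{enumerate}
\end{theorem}

The polarisation may be real, the stability condition may lie on a wall, and strictly semistable objects are allowed.

For PT-stability on three-folds, Lo \cite{Lo2} constructed a universally closed stack of finite type, and a proper algebraic space when all semistable objects are stable. Pavel and Tajakka \cite{PT} proved projectivity for coprime rank and degree. They left open the existence of a good moduli space when there are strictly semistable objects, the difficulty being that the heart is not noetherian. For Bridgeland stability conditions, proper moduli spaces are constructed in \cite{LLL}, and their projectivity is proved in \cite{NTT}. To apply those results here, one would need a Bridgeland stability condition with the same semistable objects of class $v$ as $Z$. The comparison theorems known to us, such as \cite{JLMM,Xu}, concern special choices of $Z$. We do not use Bridgeland stability.

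Part (a) is Theorem \ref{bounded}. It rests on a version for complexes of Mumford's hyperplane argument \cite[Lecture 14]{Mum}, which reduces it to a statement on pure sheaves. Part (b) consists of Theorems \ref{complete} and \ref{langton}, which adapt the minimal extension of Arinkin and Bezrukavnikov \cite{AB} and Langton's algorithm \cite{Lan}. The space $M(v)$ is then obtained from the criterion of \cite{AHLH}. Projectivity is Theorem \ref{projective}. Its main ingredient is an analogue of the Positivity Lemma of Bayer and Macr\`i \cite{BM}, in which strict positivity holds for every nonzero movable class.

\subsection{Notation}

We put $n=\dim X$ and write $N(X)$ for the numerical Grothendieck group. Tensor products and restrictions of complexes are derived. The cohomology sheaves of $E$ are $H^i(E)$, its hypercohomology is $H^i(X,E)$, and $\dim E$ is the dimension of its support. The dimension of a point is that of its closure.

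Given a real ample class $\omega$, fix an expression $\omega\equiv\sum c_iL_i$ with $c_i>0$ and $L_i$ very ample, and put $\OO(1)=\OO_X(L_1)$. For a sequence $I=(i_1,\dots,i_e)$ of length $|I|=e$, put $L_I=\prod L_{i_j}$ and $c_I=\prod c_{i_j}$. Thus $\omega^e\equiv\sum_{|I|=e}c_IL_I$. For a complex $E$ on $X$, or on a product $X\times B$, put
\[
E_I=E\otimes\OO_{D_1}\otimes\dots\otimes\OO_{D_e},
\]
where the $D_j\in|L_{i_j}|$ are general with respect to the objects under discussion. So $E_\emptyset=E$, and $E_I=0$ if $|I|>n$.

The letter $C$ and the symbol $O(\cdot)$ refer to constants that are uniform over the set of objects being considered.

\section{Background}

\subsection{$\mu$-Stability and Bounded Sets}\label{slopes}

Let $\tau_e(E)$ be the $e$-dimensional part of $ch(E)\,td(X)$. For a real ample class $\eta$, which is $\omega$ unless specified, put $a_e=\eta^e\tau_e$. A sheaf of dimension $d\geq1$ has slope $\mu=a_{d-1}/a_d$. If it is pure, it has a Harder--Narasimhan (HN) filtration, with extreme slopes $\mu_{\max}$ and $\mu_{\min}$.

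For $\eta$ in a compact set, $a_d$ has a positive lower bound, and twisting by $\OO(jL_i)$ changes slopes by $O(|j|)$. In particular, suppose that $a_d(T)$ is bounded and $\mu(T)=O(x)$. Then either of the bounds $\mu_{\max}(T)\leq Cx$ and $\mu_{\min}(T)\geq -Cx$ makes all HN slopes $O(x)$.

Let $T$ run through a bounded family of sheaves of dimension $\leq d$, and $T'$ through their subsheaves. For $|I|=d-1$ we have $\chi(T'_I)\leq h^0(T_I)$. So the numbers $L_I\tau_{d-1}(T')\in\frac12\ZZ$ are bounded above, and the slopes of the $d$-dimensional quotients of $T$ are bounded below.

We use the following form of the theorem of Maruyama, Simpson and Langer.

\begin{theorem}[{\cite[Theorem 4.4]{La}}]\label{langer}
Let $\eta$ be a very ample divisor. The pure $d$-dimensional sheaves satisfying Serre's condition $S_2$, with $a_d$ and $a_{d-1}$ fixed, $\mu_{\max}$ bounded above and (if $d\geq2$) $a_{d-2}$ bounded below, form a bounded family.
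\end{theorem}

A subset of $D^b(X)$ is \emph{bounded} if its members occur among the fibres of a perfect complex on $X\times S$ with $S$ of finite type. Equivalently, their cohomology sheaves lie in a fixed range of degrees and form a bounded family. Boundedness is preserved by duals, cones and direct summands.

A set of complexes in a fixed range of degrees is bounded as soon as $h^i(X,E(l))$ is bounded for each $i$ and $l$. Indeed, $\OO_\Delta$ is a summand of a finite extension of shifts of sheaves $\OO(l)\boxtimes\OO(l')$. So $E$ is a summand of the corresponding extension of shifts of the $R\Gamma(X,E(l))\otimes\OO(l')$.

\subsection{$t$-Structures}

Let $Y$ be a regular noetherian separated scheme of finite dimension. For $E\in D^b(Y)$ and $y\in Y$, put
\[
\sup\nolimits_yE=\sup\{i:H^i(E)_y\neq0\},\qquad \dep_yE=\inf\{i:H^i_{\mathfrak m_y}(E_y)\neq0\}.
\]
Let $\mathbf p$ be an integer-valued function on $Y$ such that neither $\mathbf p$ nor $\operatorname{codim}-\mathbf p$ decreases under specialisation. By \cite[Theorem 3.10]{AB}, the conditions $\sup_yE\leq\mathbf p(y)$ for all $y$, and $\dep_yE\geq\mathbf p(y)$ for all $y$, define a t-structure $(D^{\leq0},D^{\geq0})$. The same holds for $\mathbb G_m$-equivariant complexes, where $y$ runs through the generic points of invariant irreducible closed subsets. Truncation commutes with restriction to open subsets.

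Now let $Y$ be a smooth projective variety.

\begin{definition}
A profile is a real sequence $t=(t_e)_{e\in\ZZ}$ with $0<t_e-t_{e+1}<1$. An index $d$ is critical if $t_d\in\ZZ$. We put
\[
\PP_t=\{E\in D^b(Y):\sup\nolimits_yE\leq t_{\dim y}\leq\dep_yE\text{ for all }y\}.
\]
An exact triangle $F\to E\to G$ with all terms in $\PP_t$ is called an exact sequence in $\PP_t$. We call $F$ a strict subobject and $G=E/F$ a strict quotient.
\end{definition}

The t-structures given by $\lfloor t_{\dim y}-\varphi\rfloor$, for $\varphi\in\RR$, are nested and change only at a discrete set of $\varphi$. Hence the categories $\PP_{t-\varphi}$ form a slicing: every object has a unique filtration with factors in the $\PP_{t-\varphi}$ and decreasing $\varphi$. We call these $\varphi$ its \emph{$t$-phases}. At a generic point $y$ of the support of $E\in\PP_t$, the complex $E_y$ is concentrated in degree $t_{\dim y}$. In particular $\dim E$ is critical.

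Put $\DD E=E^\vee\otimes K_Y[\dim Y]$. By local duality, $E\in\PP_t$ if and only if, for all $i$ and all $e\geq0$,
\begin{equation}\label{support}
\dim H^i(E)\geq e\ \Rightarrow\ i\leq t_e,\qquad \dim H^i(\DD E)\geq e\ \Rightarrow\ i\leq-e-t_e.
\end{equation}
It follows that $E_I$ satisfies the same conditions for the profile $(t_{e+|I|})_e$. By Serre vanishing and duality, for $Y=X$ and $l\gg0$,
\begin{equation}\label{serre}
H^i(X,E(l))=0\ \text{ for }i>t_0,\qquad H^i(X,E(-l))=0\ \text{ for }i<t_0.
\end{equation}
The threshold for $l$ is uniform on bounded subsets of $\PP_t$.

\begin{lemma}\label{structure}
Let $d$ be critical and $q=t_d$. Define $t^\pm$ by adding $\pm\ep$ to $t_e$ for $e\leq d$, where $\ep>0$ is small.
\begin{enumerate}
\item[(a)] Every $E\in\PP_t$ fits in functorial exact sequences $A\to E\to E^+$ and $E^-\to E\to A'$ in $\PP_t$, with $E^\pm\in\PP_{t^\pm}$ and $\dim A,\dim A'\leq d$.
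\item[(b)] Let $A\in\PP_t$ have dimension $\leq d$. Then $H^i(A)=0$ for $i<q$, the sheaf $H^q(A)$ is zero or pure of dimension $d$, and $\dim H^{q+j}(A)\leq d-j-1$ for $j\geq1$.
\item[(c)] In (b), let $T'\subset H^q(A)$ be saturated. There is a strict subobject of $A$ that agrees with $T'[-q]\to A$ outside a closed subset of dimension $\leq d-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The $t^+$-phases of $E$ lie in $[0,\ep]$, and each is congruent modulo $\ZZ$ to some $t^+_e$ with $0\leq e\leq\dim Y$. So only $\ep$ and $0$ occur. Let $A$ and $E^+$ be the two factors. Since $\sup$ and $\dep$ are integers, $\PP_{t'}\subset\PP_t$ for all $t'$ near $t$, so both factors lie in $\PP_t$. The profile $t^+-\ep$ has no critical index in $(d,\dim Y]$, so $\dim A\leq d$. The second sequence is obtained from $t^-$ in the same way.

(b) If $H^i(A)$ is the lowest nonzero cohomology sheaf and $y$ is one of its associated points, then $i=\dep_yA\geq t_{\dim y}\geq q$, and $i=q$ forces $\dim y=d$. The last assertion follows from \eqref{support} and $t_{d-j}<q+j$.

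(c) Let $G$ be the cone of $T'[-q]\to A$. Pure sheaves are Cohen--Macaulay in codimension one. So $T'[-q]$ and $G$ satisfy the conditions defining $\PP_t$ outside a closed subset of dimension $\leq d-2$, and the following truncations change nothing there. Let $G_{\leq0}$ be the part of $G$ with $t$-phases $\leq0$. The fibre $F$ of $A\to G_{\leq0}$ has $t$-phases $\leq0$; let $F_0$ be its factor of $t$-phase $0$. The cone of $F_0\to A$ has $t$-phases $\geq0$. It is also an extension of $G_{\leq0}$ by the part of $F$ with negative $t$-phases, so it lies in $\PP_t$. Thus $F_0$ is the required subobject.
\end{proof}

We write $T_d(E)=H^q(A)$, where $A$ is the subobject in (a).

\subsection{Polynomial Stability}\label{poly}

A \emph{perversity function} is a map $p:\{0,\dots,n\}\to\ZZ$ with $p(d)-p(d+1)\in\{0,1\}$. Its heart $\Ap$ is defined by $\mathbf p(x)=p(\dim x)$. A member of Bayer's family is given by $p$, a real ample class $\omega$, a class $U\in A^\ast(X)_\CC$ with constant term $1$, and nonzero complex numbers $\rho_0,\dots,\rho_n$. One requires that $\operatorname{Im}(\rho_d/\rho_{d+1})>0$ and that $(-1)^{p(d)}\rho_d$ has argument in $(0,\pi]$. The central charge is
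\[
Z(E)(m)=\sum_{d=0}^n\rho_dm^d\int_X\omega^d\,ch(E)\,U.
\]
For $0\neq E\in\Ap$, the phase $\phi(E)$ is the germ of $\frac1\pi\arg Z(E)(m)$ at $m=\infty$, normalised to have limit in $(0,1]$. We write $\prec$ and $\preceq$ for inequalities that hold for $m\gg0$. The object $E$ is semistable (resp.\ stable) if $\phi(F)\preceq\phi(E)$ (resp.\ $\prec$) for all nonzero proper subobjects $F$. HN filtrations exist \cite[Theorem 3.2.2]{Bay}, and the semistable objects of a given phase form an abelian category.

Write $\rho_d=|\rho_d|e^{i\pi\theta_d}$ with $\theta_d-p(d)\in(0,1]$. Then $0<\theta_d-\theta_{d+1}<1$, and we extend $\theta$ to a profile. The heart $\Ap$ consists of the objects with $\theta$-phases in $(0,1]$. For $0\neq E\in\PP_{\theta-\varphi}$ with $0<\varphi\leq1$, the leading term of $Z(E)$ shows that $\phi(E)$ tends to $\varphi$. Hence a semistable object lies in a single $\PP_{\theta-\varphi}$, and the HN factors of an object of $\PP_{\theta-\varphi}$ remain in that category.

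From now on, $v$ is the class of a semistable object, and
\[
t=\theta-\lim_{m\to\infty}\phi(v)(m).
\]

A \emph{flat family} over $S$ is a perfect complex $\EE$ on $X\times S$ with fibres in $\Ap$. Membership of a fibre in $\Ap$ or in $\PP_t$ is invariant under field extension. It is also an open condition on $S$: apply semicontinuity of fibre dimension to the closed sets $\{y:\sup_y\EE\geq i\}$ and $\{y:\sup_y\EE^\vee\geq i\}$, whose formation commutes with base change. By spreading out a destabilising subobject, semistability is invariant under extensions of algebraically closed fields. Over an arbitrary extension of $k$, semistable means geometrically semistable. HN filtrations are defined over that field, by uniqueness and Galois descent.

\section{Boundedness of Semistable Objects}

\subsection{Pure Sheaves}

The following proposition is all that we need about sheaves. For rational $\omega$ it follows directly from Theorem \ref{langer}. For real $\omega$ we move the polarisation and use Bogomolov's inequality with the Hodge index theorem. This is the usual approach to uniform boundedness; compare \cite{PRT}.

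\begin{pro}\label{sheaves}
Let $d\geq1$. Consider a set of pure $d$-dimensional sheaves $T$ such that $a_d(T)\leq C$, $\mu_{\max}(T)\leq C$, and $L_I\tau_{|I|}(T)\geq-C$ whenever $|I|\in\{d-1,d-2\}$. Then the sheaves $T_I$ with $|I|=d-1$ form a bounded family.
\end{pro}

Put $L=\sum L_i$ and $\eta_s=(1-s)\omega+sL$ for $s\in[0,1]$.

\begin{lemma}\label{bogomolov}
Fix $d\geq2$ and $r>0$. There is a constant $C$ with the following property. If $\eta=\eta_s$, $x\geq1$, and $T$ is pure of dimension $d$ with $a_d(T)\leq r$ and HN slopes in $[-x,x]$, then $a_{d-2}(T)\leq Cx^2$.
\end{lemma}

\begin{proof}
The irreducible components $W$ of the supports have bounded degree, so they lie in a bounded family. Resolving generic fibres and using noetherian induction, we choose resolutions $\nu:\widetilde W\to W$ that also lie in a bounded family. We may assume that the ideal sheaves of the $W$, the algebras $\mathcal B=\nu_\ast\OO_{\widetilde W}$, their conductors $\mathfrak c$ and the sheaves $R^1\nu_\ast\OO_{\widetilde W}$ are bounded. So they are globally generated after a fixed twist $\OO(l_0)$.

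\emph{Step 1: reduction to integral support.} Let $T''$ be $T|_W$ modulo torsion, and let $T'$ be the kernel of $T\to T''$. There is a generically surjective map $T(-l_0)^{\oplus j}\to T'$. So the HN slopes of $T'$ are $O(x)$, and then so are those of $T''$. Repeating this a bounded number of times, we may assume that $T$ is torsion-free on $W$.

\emph{Step 2: reduction to $\mathcal B$-modules.} Inside $T\otimes k(W)$ we have $\mathfrak cT\subset T\subset\mathcal BT$. The sheaf $\mathcal BT/\mathfrak cT$ has dimension $\leq d-1$. Its multiplicity $a_{d-1}$ is bounded, because $\mathcal BT$ is locally free in codimension one on the normalisation. Let $Q=T/\mathfrak cT$. Let $Q^+\subset Q$ consist of the torsion of dimension $\leq d-2$ and the $(d-1)$-dimensional HN factors of slope $\geq0$. Then $a_{d-2}(Q)\leq a_{d-2}(Q^+)$. The sheaf $\mathcal BQ^+/Q^+$ is a quotient of some $Q^+(-l_0)^{\oplus j}$ and has bounded multiplicity, so its $a_{d-2}$ is at least $-C$.

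The preimage $T'\subset\mathcal BT$ of $\mathcal BQ^+$ is therefore a $\mathcal B$-module with $a_{d-2}(T)\leq a_{d-2}(T')+C$. Both $T$ and $T'$ lie between $\mathfrak cT$ and $\mathcal BT$, so the HN slopes of $T'$ are $O(x)$. Replace $T$ by $T'$.

\emph{Step 3: passage to $\widetilde W$.} Let $\widetilde T$ be the pullback of $T$ from the normalisation, modulo torsion. Then $T\subset\nu_\ast\widetilde T$ with cokernel of dimension $\leq d-2$, and $\dim R^i\nu_\ast\widetilde T\leq d-1-i$ for $i\geq1$.

Localise at a codimension two point of the normalisation. There $\widetilde T$ is globally generated, and it is free at the generic points of the exceptional curves. So $\rk T$ general sections generate it outside a closed subset that is finite over the base. This gives a local surjection $(R^1\nu_\ast\OO)^{\oplus\rk T}\to R^1\nu_\ast\widetilde T$, whence $a_{d-2}(R^1\nu_\ast\widetilde T)\leq C$. By Grothendieck--Riemann--Roch,
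\[
a_{d-2}(T)\leq\int_{\widetilde W}\eta^{d-2}ch(\widetilde T)\,td(\widetilde W)+C.
\]

Filter $\widetilde T$ by torsion-free sheaves $G$ that are slope stable for $\nu^\ast\eta$. Put $\xi=c_1(G)/\rk G-K_{\widetilde W}/2$. Then $\eta^{d-1}\xi/\eta^d$ is an HN slope of $T$, so it is $O(x)$.

For subsheaves $G'\subset G$, the degree of $c_1(G')$ against any fixed product of nef divisors is bounded above. Since the $L_Ic_1(G')$ are integers, the slopes of the subsheaves of smaller rank stay a positive distance below that of $G$. Thus $G$ remains stable when we add to $\nu^\ast\eta$ a small positive combination of the $\nu^\ast L_i$ and a fixed ample divisor. Choosing the sum rational and passing to the limit, we get Bogomolov's inequality $\eta^{d-2}ch_2(G)\leq\eta^{d-2}c_1(G)^2/(2\rk G)$; see \cite[Theorem 7.3.1]{HL}. With the Hodge index theorem this gives
\[
\int\eta^{d-2}ch(G)\,td(\widetilde W)\leq\frac{\rk G}2\,\eta^{d-2}\xi^2+C\leq\frac{\rk G}2\,\frac{(\eta^{d-1}\xi)^2}{\eta^d}+C\leq Cx^2.
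\]
Summing over $G$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sheaves}]
The numbers $L_I\tau_{d-1}(T)$ are bounded below, and their positive combination $a_{d-1}(T)$ is bounded above. So each is bounded. It suffices to bound $\mu_{\max}(T)$ with respect to $L$. Indeed, Theorem \ref{langer} then applies to the reflexive hulls, which agree with the $T$ outside dimension $\leq d-2$. For $d=1$ this bound is clear, so let $d\geq2$.

Let $x(s)$ be the maximum of $1$ and the absolute values of the HN slopes of $T$ for $\eta_s$. Then $x(0)\leq C$. Fix $s$, write $x=x(s)$, and let $G$ be an HN factor for $\eta_s$. The hypotheses give $a_{d-2}(T)\geq-C$ for $\eta_s$. Lemma \ref{bogomolov}, applied to the other factors, gives $a_{d-2}(G)\geq-Cx^2$. Applied to $G(\pm jL_i)$ with $j=\lceil x\rceil$, it gives
\[
a_{d-2}(G)\pm j\,\eta_s^{d-2}L_i\,\tau_{d-1}(G)\leq Cx^2.
\]
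Hence $\eta_s^{d-2}L_i\tau_{d-1}(G)=O(x)$ for each $i$. So the derivative of the slope of $G$ with respect to $s$, at the given value of $s$, is $O(x)$.

For fixed $T$, consider the subsheaves whose slope is at least that of $T$ for some $s$. By Section \ref{slopes}, their numbers $L_I\tau_d$ and $L_I\tau_{d-1}$ take finitely many values. So $x(s)$ is the maximum of finitely many rational functions that are regular on $[0,1]$. By the above, $|x'(s)|\leq Cx(s)$ for all but finitely many $s$. Therefore $x(1)\leq e^Cx(0)$.
\end{proof}

\subsection{Complexes}

\begin{lemma}\label{mumford}
Let $u$ be a profile with $u_1\notin\ZZ$. Consider a set of objects $E\in\PP_u$ whose hyperplane sections $E_{(1)}$ form a bounded set. Then $(-1)^{\lceil u_1\rceil}\chi(E)$ is bounded below. If $\chi(E)$ is bounded, then the set is bounded.
\end{lemma}

\begin{proof}
We use the triangles $E(l-1)\to E(l)\to E_{(1)}(l)$. Choose $l_0$ such that \eqref{serre} holds for all the $E_{(1)}$ and all $l\geq l_0$, with $u_1$ in place of $t_0$.

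If $i>u_1+1$, then $H^i(X,E(l-1))\to H^i(X,E(l))$ is bijective for $l\geq l_0$. Since $i>u_0$, these groups vanish for $l\gg0$. So $H^i(X,E(l_0))=0$. In the same way, $H^i(X,E(-l_0))=0$ if $i<u_1$. For each fixed $l$, the triangles now bound $h^i(X,E(l))$ for all $i$ except the unique integer $\lceil u_1\rceil$ in $[u_1,u_1+1]$. The remaining number equals $(-1)^{\lceil u_1\rceil}\chi(E)+O(1)$. Both claims follow.
\end{proof}

Say that $E\in\PP_t$ satisfies $(\ast_c)$ if $\mu_{\max}(T_d(E))\leq c$ for each critical $d\geq1$ with $T_d(E)\neq0$. This condition is preserved by direct sums.

\begin{lemma}\label{star}
Each of the following sets satisfies $(\ast_c)$ for some $c$:
\begin{enumerate}
\item[(a)] the objects of $\PP_t$ whose HN phases are $\preceq\phi(E_0)$, for a fixed nonzero $E_0\in\PP_t$;
\item[(b)] the strict subobjects of the members $E$ of a bounded subset of $\PP_t$.
\end{enumerate}
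\end{lemma}

\begin{proof}
Let $F$ be in the set, and let $T'$ be the first HN factor of $T_d(F)$. Let $A\subset F$ be the corresponding strict subobject from Lemma \ref{structure}(c).

(a) The two leading terms of $Z(A)$ show that the coefficient of $1/m$ in $\phi(A)$ is
\[
\tfrac1\pi\operatorname{Im}(\rho_{d-1}/\rho_d)\,\mu(T')+O(1).
\]
The error term is bounded because $|\omega^{d-1}D\cdot W|\leq C\,\omega^d\cdot W$ for a fixed divisor class $D$ and all effective $d$-cycles $W$. Now $\phi(A)\preceq\phi(E_0)$ and the two germs have the same limit. So $\mu(T')$ is bounded above.

(b) Put $q=t_d$. By \eqref{support}, the map $H^{-d-q}(\DD E)\to H^{-d-q}(\DD A)$ is surjective outside dimension $\leq d-2$. Its source lies in a bounded family of sheaves of dimension $\leq d$. Its target has slope $-\mu(T')$, which is therefore bounded below.
\end{proof}

\begin{theorem}[Boundedness]\label{bounded}
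The objects $E\in\PP_t$ of class $v$ that satisfy $(\ast_c)$ form a bounded set. In particular, so do the semistable objects of class $v$.
\end{theorem}

\begin{proof}
We show by descending induction on $d$ that the $E_I$ with $|I|=d$ are bounded. This is trivial for $d=n+1$. Assume it for some $d\geq1$. Each $\chi(E_I)$ is determined by $v$. So if $d$ is not critical, Lemma \ref{mumford} gives the claim for $d-1$.

Suppose that $t_d=q\in\ZZ$. Take $A\to E\to E^+$ as in Lemma \ref{structure}, and put $T=T_d(E)$. Then $A_I=T_I[-q]$ for $|I|\geq d-1$.

Let $|I|=d$. By \eqref{serre}, $H^i(X,E^+_I(-l))=0$ for $i\leq q$ and $l\gg0$. So the length of $T_I$ equals $h^q(X,E_I(-l))$, which is the length of the zero-dimensional sheaf $H^{-q}(\DD E_I)$. This is bounded. Hence $a_d(T)$ is bounded, and the $E^+_I$ form a bounded set.

Let $|I|=d-1$. Since $t^+_d=q+\ep$, Lemma \ref{mumford} gives
\[
\chi(T_I)=(-1)^q\chi(E_I)+(-1)^{q+1}\chi(E^+_I)\geq-C.
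\]
On the other hand, $\chi(T_I)=L_I\tau_{d-1}(T)+O(1)$, so $(\ast_c)$ gives $\sum c_I\chi(T_I)\leq C$. Thus each $\chi(T_I)$ is bounded. So is $\chi(E^+_I)$, and Lemma \ref{mumford} shows that the $E^+_I$ form a bounded set.

If $d\geq2$, let $|I|=d-2$. The only cohomology sheaf of $A_I$ besides $T_I$ is zero-dimensional and lies in degree $q+1$. Since $q<t^+_{d-1}<q+1$, Lemma \ref{mumford} gives
\[
\chi(T_I)\geq(-1)^q\chi(A_I)=(-1)^q\chi(E_I)+(-1)^{q+1}\chi(E^+_I)\geq-C.
\]
By the bounds already obtained, $L_I\tau_{d-2}(T)=\chi(T_I)+O(1)$.

Proposition \ref{sheaves} now shows that the $T_I$ with $|I|=d-1$ are bounded. As the corresponding $E^+_I$ are bounded, so are the $E_I$. This completes the induction. The last assertion of the theorem follows from Lemma \ref{star}(a).
\end{proof}

\noindent\textit{Remark.} If $F\subset E$ are semistable of the same phase and $E$ has class $v$, then $F\oplus E/F$ is semistable of class $v$. So such $F$ have only finitely many classes. In particular, Jordan--H\"older filtrations exist.

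\section{Completeness of the Heart}

In this section, $R\supset k$ is a discrete valuation ring with uniformiser $\varpi$, fraction field $K$ and residue field $\kappa$.

\subsection{Extending Flat Families}

Let $S$ be regular, and let $\xi\in X\times S$ lie over $s\in S$. Write $d(\xi)$ for the dimension of $\xi$ in its fibre, and put $c(\xi)=\dim\OO_{S,s}$. For a perfect complex $\EE$ on $X\times S$, we have
\begin{equation}\label{fibre}
\sup\nolimits_\xi\EE=\sup\nolimits_\xi\EE_s,\qquad\dep_\xi\EE=\dep_\xi\EE_s+c(\xi).
\end{equation}
We apply this to the three schemes
\[
\Spec R,\qquad\Spec R[x],\qquad\Spec R[x,y]/(xy-\varpi).
\]
In the last two cases, $\mathbb G_m$ acts with weight $1$ on $x$ and $-1$ on $y$, and all complexes are equivariant. Let $0$ denote the closed fixed point.

\begin{lemma}\label{extension}
Let $S$ be one of these schemes. Let $p^-$ and $p^+$ be perversity functions with $p^++\dim S\leq p^-+2$. Suppose that all fibres $E$ of a perfect complex on $X\times(S\setminus0)$ satisfy $\sup_zE\leq p^-(\dim z)$ and $\dep_zE\geq p^+(\dim z)$ for all $z$. Then the complex has an extension to $X\times S$ with the same property.
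\end{lemma}

\begin{proof}
Put $\mathbf p^-(\xi)=p^-(d(\xi))$ and $\mathbf p^+(\xi)=p^+(d(\xi))+c(\xi)$. The closure of an invariant point $\xi$ is contained in $W\times_RS$, for a closed subset $W\subset X_R$ with fibres of dimension $\leq d(\xi)$. So $d$ does not increase under specialisation of invariant points. Since $\operatorname{codim}\xi=n-d(\xi)+c(\xi)$, both functions $\mathbf p^\pm$ define t-structures. By \eqref{fibre}, we need an extension in $D^{\leq0}_{\mathbf p^-}\cap D^{\geq0}_{\mathbf p^+}$.

Choose any coherent extension and truncate it to obtain $\EE'\in D^{\leq0}_{\mathbf p^-}$. Let $\EE'\to\EE$ be its truncation to $D^{\geq0}_{\mathbf p^+}$. Neither truncation changes the complex over $S\setminus0$. The cone of $\EE'\to\EE$ lies in $D^{\leq-2}_{\mathbf p^+}\subset D^{\leq0}_{\mathbf p^-}$. Hence $\EE\in D^{\leq0}_{\mathbf p^-}$.
\end{proof}

\begin{theorem}[Completeness of the heart]\label{complete}
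For every perversity function $p$, each $E_K\in\Ap(X_K)$ extends to a flat family over $R$. If $E_K\in\PP_t$, the special fibre can be taken in $\PP_t$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{extension} with $p^\pm=p$, respectively with $p^-=\lfloor t\rfloor$ and $p^+=\lceil t\rceil$.
\end{proof}

\subsection{Extending Semistable Objects}

\begin{theorem}\label{langton}
Every semistable $E_K\in\Ap(X_K)$ extends to a flat family over $R$ with semistable special fibre.
\end{theorem}

\begin{proof}
Let $v$ be the class of $E_K$, and choose an extension $E^0$ with $E^0_\kappa\in\PP_t$. If $E^j_\kappa$ is unstable, let $F^j$ be its first HN factor and put $G^j=E^j_\kappa/F^j$. Define $E^{j+1}$ by the triangle $E^{j+1}\to E^j\to\iota_\ast G^j$, where $\iota:X_\kappa\to X_R$. The triangle $G^j[1]\to L\iota^\ast\iota_\ast G^j\to G^j$ and the octahedral axiom give an exact sequence
\[
G^j\to E^{j+1}_\kappa\to F^j
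\]
in $\PP_t$, and the map $E^{j+1}_\kappa\to E^j_\kappa$ factors through $F^j$. In particular $\phi(F^{j+1})\preceq\phi(F^j)$.

Suppose that the process does not stop. By Lemma \ref{star}(a) and Theorem \ref{bounded} over $\bar\kappa$, the objects $F^j\oplus G^j$ are bounded. So the $F^j$ have finitely many classes, and $\phi(F^j)$ is eventually constant. From then on $F^{j+1}\to F^j$ is injective, since its kernel would be a subobject of $G^j$ of phase $\phi(F^j)$. By finiteness of the classes, it is eventually an isomorphism. We renumber so that this holds for all $j$.

The construction commutes with completion, so we may assume that $R$ is complete. Let $\FF$ be the homotopy limit of the $E^j$ in $D_{\mathrm{qc}}(X_R)$. Homotopy limits commute with $R\Gamma$ and with the cone of $\varpi$. The inverse system $(E^j_\kappa)$ is pro-isomorphic to the constant system $F^0$. So the composite $\FF_\kappa\to E^1_\kappa\to F^0$ induces isomorphisms on the hypercohomology of all twists, and is therefore an isomorphism.

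Each $R\Gamma(X_R,\FF(l))$ is derived $\varpi$-complete, being a homotopy limit of perfect complexes of $R$-modules. Its reduction modulo $\varpi$ is perfect, so it is perfect by the derived Nakayama lemma. The argument with $\OO_\Delta$ in Section \ref{slopes} now shows that $\FF$ is perfect.

The triangle on $\FF\to E^0$ has special fibre $F^0\to E^0_\kappa\to G^0$. By openness of the heart, $\FF_K$ is a subobject of $E_K$. Its phase is $\phi(F^0)\succ\phi(E_K)$, a contradiction.
\end{proof}

\subsection{The Moduli Space}

\begin{theorem}\label{proper}
The stack $\MM(v)$ is algebraic, of finite type over $k$, and has affine diagonal. It has a proper good moduli space $M(v)$, whose geometric points are the S-equivalence classes.
\end{theorem}

\begin{proof}
The perfect complexes without negative self-extensions form an algebraic stack locally of finite type \cite{Lie}. Flat families form an open substack. Its diagonal is affine, because the functor of morphisms between two flat families is represented by an affine scheme over the base.

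We check that semistability is open. Take a family of class $v$ with fibres in $\PP_t$, over a scheme $S$ of finite type. For an unstable closed fibre $E$, let $F$ be the part of its HN filtration with phases $\succ\phi(v)$. Apply Lemma \ref{star}(b) to $F$ and Lemma \ref{star}(a) to $E/F$. Theorem \ref{bounded} shows that the $F\oplus E/F$ are bounded. So all these $F$ occur in one flat family of objects of phase $\succ\phi(v)$, over a base of finite type. The injections from its members to the fibres over $S$ form a scheme of finite type. Its image in $S$ is constructible, and by spreading out it is the whole unstable locus.

This locus is closed under specialisation. Indeed, let $E$ be a flat family over $R$ with $E_K$ unstable. By Theorem \ref{langton}, the first HN factor of $E_K$ has a semistable extension $F$. By semicontinuity $\Hom(F_\kappa,E_\kappa)\neq0$, so $E_\kappa$ is unstable. Thus $\MM(v)$ is an open substack, and it is of finite type by Theorem \ref{bounded}.

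By \cite[Theorem A]{AHLH}, in characteristic $0$ such a stack has a separated good moduli space if it is $\Theta$-reductive and S-complete. These two conditions say that equivariant families over $S\setminus0$ extend uniquely over $S$, for the two surfaces $S$ above. The space is proper if the stack also satisfies the existence part of the valuative criterion, which is Theorem \ref{langton}.

Uniqueness of the extension holds because the diagonal is affine. Lemma \ref{extension} with $p^\pm=p$ gives a flat extension. Its fibre at $0$ is a graded object $\bigoplus G_i$ of $\Ap(X_\kappa)$, which we must show to be semistable. An equivariant flat family over $\Spec\kappa[x]$ gives a filtration in $\Ap$ of the fibre at $1$, with the fibre at $0$ as associated graded: the steps are its weight components, since the cones of multiplication by $x$ lie in $\Ap$. So the $G_i$ are the factors of a filtration of a semistable object. It suffices to show that each nonzero $G_i$ has phase $\phi(v)$.

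If $S=\Spec R[x]$, then $G_i$ has the class of a summand of the semistable fibre over the point $x=0$ of $\Spec K[x]$, and the claim follows. If $S=\Spec R[x,y]/(xy-\varpi)$, the two axes give filtrations in opposite directions. So both $\bigoplus_{i\leq j}G_i$ and $\bigoplus_{i>j}G_i$ have the class of a subobject of a semistable object of class $v$. Their classes add up to $v$, so both have phase $\phi(v)$ or vanish. The claim follows again.

Finally, every semistable object degenerates to the sum of its Jordan--H\"older factors. If a polystable $E$ specialises to a semistable $E'$, then semicontinuity of $\Hom$ from its stable summands gives an injection $E\to E'$, which is an isomorphism. So the closed points of $\MM(v)$ are the polystable objects, over $k$ and over any algebraically closed extension.
\end{proof}

\section{Projectivity of the Moduli Space}

\begin{theorem}\label{projective}
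The algebraic space $M=M(v)$ is a projective scheme.
\end{theorem}

The variety $X$ and the cycles representing $\omega$, $U$ and $v$ are defined over a countable algebraically closed field. Good moduli spaces commute with field extension, and projectivity is insensitive to extensions of algebraically closed fields. We may therefore assume that $k=\CC$.

\subsection{Determinant Classes}

Every linear form $u:N(X)\to\RR$ can be written as $\chi(-\otimes T)$ with $T\in K(X)_\RR$. Let $B$ be a smooth projective variety and $\GG\in D^b(X\times B)$. We put
\[
V(\GG)=R\pr_{B\ast}\GG,\qquad V^i(\GG)=H^i(V(\GG)),\qquad\lambda_\GG(u)=c_1(V(\GG\otimes T))\in N^1(B)_\RR.
\]
By Riemann--Roch on curves mapping to $B$, the last class depends only on $u$.

Let $\Lambda$ be the space of forms $u$ that vanish on all Jordan--H\"older factors of the objects of $\MM(v)$. It is defined over $\mathbb Q$. If $T\in K(X)$ defines a form in $\Lambda$, then the automorphisms of polystable objects act trivially on the determinant of $R\Gamma(X,E\otimes T)$. So this line bundle descends to $M$ \cite[Theorem 10.3]{Alp}. We obtain a linear map $\lambda:\Lambda\to N^1(M)_\RR$.

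Write $Z(v)=\sum_{j\leq e}z_jm^j$ with $z_e\neq0$, and put
\[
\Psi(F)=m^{-e}\operatorname{Im}\bigl(Z(F)\overline{Z(v)}\bigr)=\sum_{d=-e}^n\Psi_d(F)\,m^d.
\]
For $0\neq F\in\Ap$ and $m\gg0$, this has the sign of $\phi(F)-\phi(v)$. In particular $\Psi_d\in\Lambda$. For $d\geq0$ we have $\Psi_d(F)=\int\omega^d\,ch(F)\,U'_d$, where $U'_d$ is a real class with constant term
\[
s_d=\operatorname{Im}(\rho_d\bar z_e)=|\rho_dz_e|\sin(\pi t_d).
\]
Since $ch(\OO_I)$ is $L_I$ times a class with constant term $1$, there are $T^I\in K(X)_\RR$ of rank $s_d$ such that
\begin{equation}\label{psi}
\Psi_d(F)=\sum_{|I|=d}c_I\,\chi(F_I\otimes T^I).
\end{equation}

A class $\alpha\in N_1(B)_\RR$ is \emph{movable} if it is nonnegative on effective divisors. Given $f:B\to M$, put
\[
\ell(\alpha)=-\sum_d\bigl(f^\ast\lambda(\Psi_d)\cdot\alpha\bigr)\,m^d.
\]

\begin{pro}\label{positivity}
If $f$ is generically finite onto its image and $\alpha\neq0$ is movable, then $\ell(\alpha)\succ0$.
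\end{pro}

The proof occupies the next three subsections. We will filter a family over $B$ according to its slopes in the direction of $B$, passing from the points of $X$ of large dimension to those of small dimension.

\subsection{Weights}

Fix $B$ of dimension $b\geq1$ and a movable class $\alpha\neq0$. The \emph{degree} of a divisor is its product with $\alpha$. A proper closed subset of $B$ is \emph{negligible} if its divisorial components have degree $0$. A sheaf is negligible if its support is.

For $w\in\RR$ and a coherent sheaf $V$ on $B$, put $\deg_wV=c_1(V)\cdot\alpha-w\rk V$. Write $V\leq w$ if every subsheaf has $\deg_w\leq0$, and $V\geq w$ if every quotient has $\deg_w\geq0$. Both properties are closed under extensions, and can be checked outside a negligible subset. A torsion sheaf is always $\geq w$, and it is $\leq w$ exactly when it is negligible. We say that $V$ has \emph{weight $w$} if both properties hold. Thus a torsion-free sheaf has weight $w$ if it is $\alpha$-semistable of slope $w$. Torsion-free sheaves have HN filtrations with respect to $\alpha$ \cite[Section 2]{GKP}.

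For $V\in D^b(B)$, consider the conditions
\[
(N_i)\qquad H^i(V)\leq w\quad\text{and}\quad H^{i-1}(V)\geq w.
\]
We say that $V$ has weight $w$ if all of them hold, that is, if all $H^i(V)$ have weight $w$.

\begin{lemma}\label{Ni}
\begin{enumerate}
\item[(a)] Each condition $(N_i)$ is closed under extensions. So the complexes of weight $w$ form a thick subcategory.
\item[(b)] If $V$ satisfies $(N_i)$ for all $i\neq j$, then $(-1)^j\deg_wV\geq0$. Equality holds only if $V$ has weight $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $V'\to V\to V''$ be a triangle whose outer terms satisfy $(N_i)$. The image of $\partial:H^{i-1}(V'')\to H^i(V')$ has $\deg_w=0$. Hence $\ker\partial\geq w$ and $\operatorname{coker}\partial\leq w$. The long exact sequence gives $(N_i)$ for $V$.

(b) We have $H^j(V)\geq w$ and $H^{j-1}(V)\leq w$, and the other cohomology sheaves have weight $w$. So $(-1)^j\deg_wV$ is the sum of the nonnegative numbers $\deg_wH^j(V)$ and $-\deg_wH^{j-1}(V)$. If both vanish, then both sheaves have weight $w$.
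\end{proof}

Let $\PP_B\subset D^b(X\times B)$ be the category defined by the profile $(t_{e-b})_e$. The general fibres over $B$ of an exact sequence in $\PP_B$ form an exact sequence in $\PP_t$. From now on, the divisors defining $\GG_I$ are very general.

\begin{definition}
Let $d\geq0$. An object $\GG\in\PP_B$ has weight $w$ at level $d$ if $V(\GG_I\otimes T)$ has weight $w$ for all $|I|=d$ and all $T\in D^b(X)$. A $d$-filtration of $\GG$ is a filtration in $\PP_B$ whose factors $\GG_1,\dots,\GG_r$, starting with the subobject, have weights $w_1>\dots>w_r$ at level $d$.
\end{definition}

By Lemma \ref{Ni}(a), it is enough to test $T=\OO(l)$ for all $l$. Weight $w$ at level $d$ implies weight $w$ at level $d+1$, and every object has every weight at level $n+1$. If $\GG$ has weight $w$ at level $d$ and general fibre $G$, then \eqref{psi} gives
\begin{equation}\label{pure}
\lambda_\GG(\Psi_j)\cdot\alpha=w\,\Psi_j(G)\qquad\text{for }j\geq d,\text{ and for all }j\text{ if }d=0.
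\end{equation}

\begin{lemma}\label{vanishing}
Let $\GG\in\PP_B$ and $|I|=d$.
\begin{enumerate}
\item[(a)] For $l\gg0$, the sheaf $V^i(\GG_I(l))$ is torsion if $i>t_d$, and negligible if $i>t_{d-1}$.
\item[(b)] For $l\gg0$, the sheaf $V^i(\GG_I(-l))$ is negligible if $i<t_d$.
\item[(c)] Suppose that $\GG$ has weight $w$ at level $d+1$. Then the validity of $(N_i)$ for $V(\GG_I(l))$ is independent of $l\in\ZZ$, and it holds for $i\notin[t_d,t_d+1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $l\gg0$ the sheaf is the direct image of $H^i(\GG_I)(l)$. By \eqref{support}, this has dimension $<b$ if $i>t_d$, and dimension $<b-1$ if $i>t_{d-1}$.

(b) Put $V=V(\GG_I(-l))$. By Grothendieck duality and the second half of \eqref{support}, $H^i(V^\vee)$ is torsion for $i>-t_d$, and vanishes in codimension one for $i>1-t_{d-1}$. Over a discrete valuation ring, $H^i(V)$ has the rank of $H^{-i}(V^\vee)$ and the torsion of $H^{1-i}(V^\vee)$. Both vanish for $i<t_d$.

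(c) The cone of $V(\GG_I(l-1))\to V(\GG_I(l))$ has weight $w$, so Lemma \ref{Ni}(a) gives the independence. Now use (a) for $i>t_d+1$, and (b) for $i<t_d$.
\end{proof}

The lemma holds for any profile, and we will also apply it to $t^\pm$.

\subsection{Lowering the Level}

At an index that is not critical, we get an inequality of Bogomolov type.

\begin{lemma}\label{noncritical}
Suppose that $d\in[0,n]$ is not critical. Let $\GG\in\PP_B$ have weight $w$ at level $d+1$ and general fibre $G$. Then $\lambda_\GG(\Psi_d)\cdot\alpha\leq w\,\Psi_d(G)$. Equality holds only if $\GG$ has weight $w$ at level $d$.
\end{lemma}

\begin{proof}
For $|I|=d$, define a linear form on $K(X)_\RR$ by
\[
\delta_I(T)=(-1)^{\lceil t_d\rceil}\deg_wV(\GG_I\otimes T).
\]
The hypothesis gives $\delta_I(T(1))=\delta_I(T)$. If $T$ is a vector bundle, then $\GG\otimes T$ satisfies the same hypothesis as $\GG$. So $\delta_I(T)\geq0$, by Lemmas \ref{vanishing}(c) and \ref{Ni}(b).

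We claim that $\delta_I(T)=\rk(T)\,\delta_I(\OO)$. We may assume that $T$ is a globally generated vector bundle. For large $j$, the bundle $T^{\oplus j}$ has a trivial subbundle of rank $j\rk T-n$. So $j\delta_I(T)\geq(j\rk T-n)\delta_I(\OO)$. Letting $j\to\infty$ gives $\delta_I(T)\geq\rk(T)\delta_I(\OO)$, and by twisting this holds for every vector bundle. Applied to the kernel of a surjection $\OO^{\oplus j}\to T$, it gives the opposite inequality.

The sign of $s_d$ is $-(-1)^{\lceil t_d\rceil}$. So \eqref{psi} gives
\[
\lambda_\GG(\Psi_d)\cdot\alpha-w\,\Psi_d(G)=-|s_d|\sum_{|I|=d}c_I\,\delta_I(\OO)\leq0.
\]
If equality holds, then $\delta_I(\OO(l))=0$ for all $I$ and $l$, and Lemma \ref{Ni}(b) applies.
\end{proof}

At a critical index we refine the filtration instead. We will be able to assume the following condition:
\begin{itemize}
\item[$(\dagger)$] The polar divisor of every nonconstant rational function on $B$ has positive degree.
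\end{itemize}
For the rest of this subsection, assume $(\dagger)$, let $d\in[0,n]$ be critical, and put $q=t_d$. Call $\NN\in\PP_B$ \emph{null} if $\dim\NN\leq d+b$ and each $(d+b)$-dimensional component of its support either is a product $W\times B$ or lies over a negligible subset of $B$. For $|I|=d+1$, the object $\NN_I$ is then supported over a negligible subset. So a null object has every weight at level $d+1$.

\begin{lemma}\label{null}
Let $\NN\in\PP_B$ have dimension $\leq d+b$.
\begin{enumerate}
\item[(a)] If $V^q(\NN_I(l))$ is negligible for $I=(1,\dots,1)$ of length $d+1$ and some $l$, then $\NN$ is null.
\item[(b)] If $\NN$ is null, then it has a $d$-filtration with null factors.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathcal T=H^q(\NN)$. By Lemma \ref{structure}(b), the other cohomology sheaves have dimension $\leq d+b-2$. After restriction with $|I|\geq d$, any subset of that dimension lies over a subset of $B$ of codimension $\geq2$, and can be ignored.

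(a) The first Chern class of $V^q(\NN_I(l))$ is $\pr_{B\ast}(L_1^{d+1}\cdot[\mathcal T])$. So for each component $\mathcal W$ of the support of $\mathcal T$, the effective divisor class $\pr_{B\ast}(L_1^{d+1}\cdot\mathcal W)$ has degree $0$. If $\mathcal W$ maps onto a divisor, this class is a positive multiple of that divisor, which is therefore negligible. If $\mathcal W$ dominates $B$, the Chow forms of its fibres define a rational map from $B$ to a projective space, and this class is the pullback of a hyperplane. By $(\dagger)$ the map is constant, so $\mathcal W=W\times B$.

(b) If no component $W\times B$ occurs, then $\NN$ has every weight at level $d$. Otherwise, let $z$ be the generic point of one such $W$. Localise $\mathcal T$ at $z$ and divide by its $\OO_B$-torsion. This gives a sheaf on $\Spec(\OO_{X,z}/\mathfrak m_z^j)\times B$ for some $j$. After choosing a coefficient field, we view it as a torsion-free sheaf on $B_{\CC(z)}$ on which $\OO_{X,z}$ acts by endomorphisms.

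Its HN filtration for $\alpha$ is defined over $\CC(z)$ by Galois descent, and is preserved by these endomorphisms. If an HN factor has weight $w$, then so do its $\mathfrak m_z$-adic graded pieces, because images and cokernels of maps between sheaves of weight $w$ have weight $w$. The same is true of the fibres of these pieces at very general points of $W$.

Combine these filtrations for the various $W$ according to weight, and take the corresponding saturated subsheaves of $\mathcal T$. Repeated use of Lemma \ref{structure}(c) gives a filtration of $\NN$ with null factors. For $|I|=d$, the chosen divisors meet each $W$ transversally in very general points. Let $\NN'$ be the factor belonging to $w$. Outside a negligible subset, $V(\NN'_I(l))[q]$ is an iterated extension of the fibres just considered. So it has weight $w$.
\end{proof}

\begin{lemma}\label{critical}
If $\GG\in\PP_B$ has a $(d+1)$-filtration with weights $w_1>\dots>w_r$, then it has a $d$-filtration in which each factor is null or has one of the weights $w_i$.
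\end{lemma}

\begin{proof}
Consider the following conditions on an object of $\PP_B$, imposed for all $|I|=d$ and $l\gg0$:
\[
(Q_w)\quad V^q(\GG_I(l))\geq w,\qquad\qquad(S_w)\quad V^q(\GG_I(-l))\leq w.
\]
By Lemma \ref{vanishing}, the sheaves $V^{q+1}(\GG_I(l))$ and $V^{q-1}(\GG_I(-l))$ are negligible. This has two consequences. First, both conditions are closed under extensions, $(Q_w)$ passes to strict quotients, and $(S_w)$ passes to strict subobjects. Second, they supply the conditions $(N_{q+1})$ and $(N_q)$ that are missing from Lemma \ref{vanishing}(c). So an object of weight $w$ at level $d+1$ that satisfies $(Q_w)$ and $(S_w)$ has weight $w$ at level $d$.

\emph{The case $r=1$.} Put $w=w_1$. Take the sequence $\GG^-\to\GG\to\NN$ given by Lemma \ref{structure}(a) for the critical index $d+b$. For $|I|=d+1$ and $l\gg0$, consider
\[
V^q(\GG_I(l))\to V^q(\NN_I(l))\to V^{q+1}(\GG^-_I(l)).
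\]
By Lemma \ref{vanishing}(a), the first term is torsion and the last is negligible. The first also has weight $w$, so it is negligible too. By Lemma \ref{null}, $\NN$ is null and has a $d$-filtration. Let $\GG'\subset\GG$ be the preimage of the part with weights $\geq w$. Since $t^-_d<q$, Lemma \ref{vanishing}(a) shows that $\GG^-$ satisfies $(Q_w)$. Hence $\GG'$ satisfies $(Q_w)$, and it still has weight $w$ at level $d+1$.

Next take the sequence $\NN'\to\GG'\to\GG^+$ given by Lemma \ref{structure}(a). For $|I|=d+1$ and $l\gg0$, the sheaf $V^{q-1}(\GG^+_I(-l))$ is negligible. So the torsion sheaf $V^q(\NN'_I(-l))$ maps with negligible kernel to a sheaf of weight $w$, and is itself negligible. Thus $\NN'$ is null. Let $\NN''\subset\NN'$ be the part of its $d$-filtration with weights $>w$. Since $t^+_d>q$, Lemma \ref{vanishing}(b) shows that $\GG^+$ satisfies $(S_w)$. Hence $\GG'/\NN''$ satisfies both $(S_w)$ and $(Q_w)$, and so has weight $w$ at level $d$. The pieces $\NN''$, $\GG'/\NN''$ and $\GG/\GG'$ give the required filtration.

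\emph{The case $r>1$.} We use induction on $r$. Let $\FF=\GG_1$ and $\QQ=\GG/\FF$, and take a $d$-filtration of $\QQ$ as in the statement. Its factors of weight $\geq w_1$ are null; move them from $\QQ$ into $\FF$. The new $\FF$ still has weight $w_1$ at level $d+1$. Apply the case $r=1$ to it, and move the resulting factors of weight $<w_1$, which are null, into $\QQ$.

Now $\FF$ has a $d$-filtration with weights $\geq w_1$. The new $\QQ$ is an iterated extension of objects of weights $<w_1$ at level $d$, so it satisfies $(S_{w_1})$. Those of its factors that are not null occur in decreasing order, with weights among $w_2,\dots,w_r$. Merging the null factors with their neighbours gives a $(d+1)$-filtration of $\QQ$ with weights among $w_2,\dots,w_r$. By induction, $\QQ$ has a $d$-filtration as in the statement.

Suppose that its first factor has weight $>w_1$. This factor is null and satisfies $(S_{w_1})$, so its support has no component $W\times B$ with $\dim W=d$. It then has every weight at level $d$, and we merge it with the next factor, or give it weight $w_1$ if there is none. So we may assume that all weights of $\QQ$ are $\leq w_1$. Concatenate the filtrations of $\FF$ and $\QQ$, merging factors of equal weight.
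\end{proof}

\subsection{Positivity}

\begin{lemma}\label{constant}
Assume $(\dagger)$. Let $\EE\in\PP_B$ restrict to a semistable flat family of class $v'$ over an open subset $B^\circ$ whose complement has codimension $\geq2$. Suppose that the very general fibre is stable and that $\EE$ has weight $w$ at level $0$. Then the induced map $g:B^\circ\to M(v')$ is constant.
\end{lemma}

\begin{proof}
Suppose not, and pull back a nonconstant rational function from the closure of the image of $g$. By $(\dagger)$, it has a pole along a prime divisor $D$ of positive degree. The set $g(D\cap B^\circ)$ is not dense in $g(B^\circ)$.

Let $\mathcal K$ be the direct image on $B\times B$ of $\EE^{(1)}\otimes(\EE^\vee\otimes\OO_D)^{(2)}\otimes K_X[n]$, where the superscripts denote the two pullbacks to $X\times B\times B$. By Serre duality and base change, over $B^\circ\times B^\circ$ the complex $\mathcal K$ lies in degrees $\leq0$, and $H^0(\mathcal K)$ has support
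\[
\{(y,y'):y'\in D,\ \Hom(\EE_y,\EE_{y'})\neq0\}.
\]
This set contains the diagonal of $D\cap B^\circ$. It does not dominate the first factor, because a nonzero map from a stable $\EE_y$ to $\EE_{y'}$ is an isomorphism. So some irreducible component of the support of $H^0(\mathcal K)$ projects onto $D$.

For a sufficiently ample line bundle $A$ on $B$, put $T=R\pr_{X\ast}(\EE^\vee\otimes A|_D)\otimes K_X[n]$. Then
\[
V^0(\EE\otimes T)=\pr_{1\ast}\bigl(H^0(\mathcal K)\otimes\pr_2^\ast A\bigr)
\]
has a subsheaf with support $D$. This is impossible for a sheaf of weight $w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{positivity}]
We use induction on $b=\dim B$. Let $\sigma:B'\to B$ be a generically finite surjection from a smooth projective variety. Then $\alpha'\cdot D=\alpha\cdot\sigma_\ast D$ defines a nonzero movable class with $\ell(\alpha')=\deg(\sigma)\,\ell(\alpha)$. So we may replace $B$ by $B'$. In this way we arrange that the generic point of $B$ lifts to a direct sum of geometrically stable objects defined over $\CC(B)$.

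\emph{Step 1: reduction to $(\dagger)$.} Suppose that $(\dagger)$ fails, so that $b\geq2$. After blowing up, there is a nonconstant morphism $B\to\mathbb P^1$ whose fibres have degree $0$. Let $F$ be a very general fibre. If a divisor $D$ is big on $F$, then it is big on the generic fibre. So $D+jF$ is big for $j\gg0$, and $D\cdot\alpha\geq0$.

Thus $\alpha$ is nonnegative on the preimage of the big cone under $N^1(B)_\RR\to N^1(F)_\RR$. By the Hahn--Banach theorem, $\alpha$ is a sum of pushforwards of movable classes on the components of $F$, not all zero. These components are smooth and generically finite over their images in $M$. So the induction hypothesis gives $\ell(\alpha)\succ0$. From now on we assume $(\dagger)$.

\emph{Step 2: families.} Each stable summand extends to a semistable family over a dense open subset of $B$. Apply Theorem \ref{langton} at the finitely many missing points of codimension one, spread out and glue. We obtain semistable families over an open subset $B^\circ$ whose complement has codimension $\geq2$. Their very general fibres are stable.

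By \eqref{fibre} and the inequalities $t_d\leq t_{d-c}\leq t_d+c$ for $c\geq0$, these families satisfy the conditions defining $\PP_B$ over $B^\circ$. Extending them and truncating, we obtain objects $\EE^1,\dots,\EE^h\in\PP_B$ with $f^\ast\lambda=\sum\lambda_{\EE^j}$ on $\Lambda$. Since $f$ is not constant, at least one $\EE^j$ induces a nonconstant map to its moduli space. By Lemma \ref{constant}, it now suffices to prove the following for each $\EE=\EE^j$: the Laurent polynomial
\[
\ell_\EE=-\sum_d(\lambda_\EE(\Psi_d)\cdot\alpha)\,m^d
\]
is $\succeq0$, and it vanishes only if $\EE$ has a weight at level $0$.

\emph{Step 3: the inequality.} Let $d\geq0$ be minimal such that $\EE$ has a $d$-filtration; we have $d\leq n+1$. Let $\GG_a$ be its factors and $w_a$ their weights. On a very general fibre $E$, it gives strict subobjects $F_1\subset\dots\subset F_r=E$ with factors $G_a$. Since $\Psi(E)=0$ and $E$ is stable,
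\[
\Phi:=-\sum_aw_a\Psi(G_a)=-\sum_{a<r}(w_a-w_{a+1})\Psi(F_a)\succeq0,
\]
with equality only if each $F_a$ is $0$ or $E$.

Suppose that $d>0$. By Lemma \ref{critical}, the index $d-1$ is not critical. By \eqref{pure}, $\ell_\EE$ and $\Phi$ have the same coefficients in degrees $\geq d$. By minimality of $d$, some $\GG_a$ fails to have weight $w_a$ at level $d-1$. So Lemma \ref{noncritical} shows that the coefficient of $m^{d-1}$ in $\ell_\EE$ is strictly larger than that in $\Phi$. Hence $\ell_\EE\succ\Phi\succeq0$.

Suppose that $d=0$. Then $\ell_\EE=\Phi$ by \eqref{pure}. If this vanishes, exactly one $G_a$ is nonzero. For the other factors $\GG_{a'}$, the sheaves $V^i(\GG_{a'}\otimes T)$ are torsion and have a weight, so they are negligible. Hence $\EE$ has weight $w_a$ at level $0$.
\end{proof}

\subsection{Ampleness}

\begin{proof}[Proof of Theorem \ref{projective}]
A curve class $\alpha$ on a projective variety mapping to $M$ defines an element $\gamma(\alpha)\in\Lambda^\ast$, namely $u\mapsto\lambda(u)\cdot\alpha$. The Laurent polynomial $\ell(\alpha)$ is a linear function of $\gamma(\alpha)$, which we again denote by $\ell$. By Proposition \ref{positivity}, $\gamma(\Gamma)\neq0$ for every irreducible curve $\Gamma\subset M$. Fix a norm on $\Lambda^\ast$, and let $\Sigma$ be the closure of the set of all $\gamma(\Gamma)/\|\gamma(\Gamma)\|$.

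We claim that $\ell\succ0$ on $\Sigma$. Let $\gamma\in\Sigma$ be the limit along a sequence of curves $\Gamma_i$. Let $W\subset M$ be a minimal closed subset containing $\Gamma_i$ for infinitely many $i$, and pass to that subsequence. Then $W$ is irreducible, and each proper closed subset of $W$ contains $\Gamma_i$ for only finitely many $i$.

By Chow's lemma and resolution, there is a generically finite surjection $B\to W$ with $B$ smooth and projective. Lift the $\Gamma_i$ to irreducible curves in $B$, and divide their classes by their degrees against an ample divisor. A subsequence converges to a class $\alpha\neq0$. Each prime divisor of $B$ contains only finitely many of the lifts, so $\alpha$ is movable. By Proposition \ref{positivity}, $\ell(\alpha)\succ0$. In particular $\gamma(\alpha)\neq0$, so $\gamma=\gamma(\alpha)/\|\gamma(\alpha)\|$. This proves the claim.

The convex hull of $\Sigma$ is therefore compact and does not contain $0$. So there are a rational $u\in\Lambda$ and $\ep>0$ such that
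\[
\lambda(u)\cdot\Gamma\geq\ep\|\gamma(\Gamma)\|
\]
for all irreducible curves $\Gamma\subset M$. After scaling, $\lambda(u)$ is the class of a nef line bundle $\mathcal L$ on $M$.

Let $W\subset M$ be any integral closed subspace of positive dimension, and choose $B\to W$ as above. A nonzero movable class $\alpha$ on $B$ is nonnegative on ample divisors, so it is a limit of effective real curve classes. Hence $\mathcal L\cdot\alpha\geq\ep\|\gamma(\alpha)\|$, which is positive by Proposition \ref{positivity}. By duality of cones, $\mathcal L$ is big on $B$. As it is also nef, $\mathcal L^{\dim W}\cdot W>0$. By the Nakai--Moishezon criterion for proper algebraic spaces \cite[Theorem 3.11]{Kol}, $\mathcal L$ is ample.
\end{proof}

Theorems \ref{bounded}, \ref{complete}, \ref{langton}, \ref{proper} and \ref{projective} together prove Theorem \ref{main}.

\smallskip
\noindent\textit{Remark.} Take $n=3$ and $p=(0,0,-1,-1)$, and let the arguments of $-\rho_2,\rho_0,-\rho_3,\rho_1$ be strictly decreasing. This is PT-stability in the sense of \cite{Lo1}. So PT-semistable objects have a projective good moduli space for every Chern character, which answers the question left open in \cite{PT}.

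\begin{thebibliography}{AHLH}
\bibitem[Alp]{Alp} J. Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier 63 (2013).
\bibitem[AHLH]{AHLH} J. Alper, D. Halpern-Leistner and J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).
\bibitem[AB]{AB} D. Arinkin and R. Bezrukavnikov, \emph{Perverse coherent sheaves}, Mosc. Math. J. 10 (2010).
\bibitem[Bay]{Bay} A. Bayer, \emph{Polynomial Bridgeland stability conditions and the large volume limit}, Geom. Topol. 13 (2009).
\bibitem[BM]{BM} A. Bayer and E. Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).
\bibitem[GKP]{GKP} D. Greb, S. Kebekus and T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).
\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
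\bibitem[JLMM]{JLMM} M. Jardim, J. Lo, A. Maciocia and C. Martinez, \emph{Higher rank DT/PT wall-crossing in Bridgeland stability}, arXiv:2503.20008.
\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. 32 (1990).
\bibitem[La]{La} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).
\bibitem[Lan]{Lan} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
\bibitem[LLL+]{LLL} C. Li, Z. Liu, Z. Liu, E. Macr\`i, A. Perry, P. Stellari and X. Zhao, \emph{Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.
\bibitem[Lie]{Lie} M. Lieblich, \emph{Moduli of complexes on a proper morphism}, J. Algebraic Geom. 15 (2006).
\bibitem[Lo1]{Lo1} J. Lo, \emph{Moduli of PT-semistable objects I}, arXiv:1011.5688.
\bibitem[Lo2]{Lo2} J. Lo, \emph{Moduli of PT-semistable objects II}, arXiv:1011.6306.
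\bibitem[Mum]{Mum} D. Mumford, \emph{Lectures on curves on an algebraic surface}, Princeton Univ. Press, 1966.
\bibitem[NTT]{NTT} H. Nuer, T. Tajakka and S. Tirabassi, \emph{Projectivity of Bridgeland moduli spaces on twisted varieties}, arXiv:2612.35369.
\bibitem[PRT]{PRT} M. Pavel, J. Ross and M. Toma, \emph{Uniform boundedness of semistable pure sheaves on projective manifolds}, arXiv:2403.12855.
\bibitem[PaTa]{PT} M. Pavel and T. Tajakka, \emph{Projectivity of moduli spaces in the higher-rank DT/PT correspondence}, arXiv:2502.14530.
\bibitem[Xu]{Xu} C. Xu, \emph{Bridgeland stability and Gieseker stability I: Limit stability}, arXiv:2610.37032.
\end{thebibliography}

\end{document}
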